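\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\title{Homeomorphisms of arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

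\begin{document}

\begin{abstract}
Koll\'ar, Lieblich, Olsson and Sawin proved that many normal projective varieties can be recovered from their Zariski topological space. For two-dimensional schemes over the integers or over a finite field, this is known to fail in general. We classify normal arithmetic surfaces up to homeomorphism. If the generic fibre is proper, every homeomorphism comes from a unique isomorphism of schemes. If it is not, the surface is homeomorphic to $\Spec\Z[x]$, as R.~Wiegand conjectured in the affine case. We also prove the first statement, up to perfection, for fibred surfaces over algebraic extensions of finite fields.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and results}

Let $|X|$ denote the topological space of a scheme $X$. When $X$ is a surface, this space records only which closed points lie on which curves. Koll\'ar, Lieblich, Olsson and Sawin~\cite{Kollar,KLOS} asked when $|X|$ determines $X$. They showed that it does for normal, projective, geometrically irreducible varieties of characteristic zero, provided the dimension is at least $4$, or at least $3$ over finitely generated fields, or at least $2$ over uncountable fields. Recently Castle and O'Gorman~\cite{CO} treated quasi-projective varieties of any characteristic, over uncountable algebraically closed fields.

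In one range the known results point the other way. Call a field \emph{locally finite} if it is algebraic over a finite field. R.~Wiegand~\cite{W1,W2} proved that all irreducible affine surfaces over such fields are homeomorphic to each other, and to $\Spec\Z[x]$. Wiegand and Krauter~\cite{WK} proved that the space $|\PP^2_{\Fpbar}|$ does not depend on $p$, and every smooth projective surface of Picard number one over $\Fpbar$ has this same space~\cite[Lemma~7.1]{LO}. Accordingly, these surfaces appear in~\cite{Kollar,KLOS} as a source of counterexamples.

For surfaces over $\Z$ the picture was incomplete on both sides. Wiegand conjectured that every two-dimensional domain finitely generated over $\Z$ has its spectrum homeomorphic to $\Spec\Z[x]$; see~\cite{SW} for a partial result. The projective line over $\Z$ is known to have a different topology, and a description of it on the model of Wiegand's has been sought, see~\cite{CE,WW}.

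In this article we settle the reconstruction problem for normal arithmetic surfaces. By a \emph{surface} we mean an integral scheme of dimension $2$, quasi-projective over $\Z$ or over a locally finite field. It is \emph{arithmetic} if its function field has characteristic zero. Its generic fibre $X_\Q$ is then a curve over $\Q$.

\begin{theorem}\label{thm:rigid}
Let $X$ be a normal arithmetic surface whose generic fibre is proper, and let $Y$ be any normal surface. Then every homeomorphism $|X|\to|Y|$ is induced by a unique isomorphism of schemes. In particular, $\Homeo(|X|)=\Aut(X)$.
\end{theorem}

For instance, the homeomorphism group of $|\PP^1_\Z|$ is $\mathrm{PGL}_2(\Z)$. A smooth projective geometrically connected curve over a number field, and the number field itself, can be read off from the topology of any normal projective model. The remaining arithmetic surfaces behave in the opposite way.

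\begin{theorem}\label{thm:flexible}
Let $X$ be an arithmetic surface, normal or not, whose generic fibre is not proper. Then $|X|$ is homeomorphic to $|\Spec\Z[x]|$.
\end{theorem}

Together with Wiegand's theorem in characteristic $p$, this proves his conjecture. The two theorems give the announced classification: \emph{two normal arithmetic surfaces are homeomorphic if and only if they are isomorphic, or neither has a proper generic fibre.}

The proof of Theorem~\ref{thm:rigid} also works in characteristic $p$. There, purely inseparable maps are homeomorphisms, so the most one can recover is the perfection $X^\perf$. This scheme has the same space as $X$, and is obtained by adjoining all $p$-power roots of functions.

\begin{theorem}\label{thm:finite}
Let $X$ be a normal surface over a locally finite field, which admits a dominant morphism to a curve with proper generic fibre. Let $Y$ be any normal surface, and $\Phi\colon|X|\to|Y|$ a homeomorphism. Then $Y$ has the same characteristic as $X$, and $\Phi$ is induced by an isomorphism $X^\perf\to Y^\perf$, unique up to a power of Frobenius.
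\end{theorem}

This covers projective ruled and elliptic surfaces, products of projective curves, and a suitable blow-up of every projective surface. The fibration cannot simply be omitted.

\begin{proposition}\label{prop:few}
Let $X$ be a smooth projective surface over $\Fpbar$ with only finitely many irreducible curves of self-intersection $\leqslant 0$. Then some homeomorphisms of $|X|$ are not induced by automorphisms of $X^\perf$.
\end{proposition}

\subsection{Idea of the proof of Theorems~\ref{thm:rigid} and~\ref{thm:finite}}

Our argument has a parallel in the reconstruction of a topological surface from its fine curve graph by Le~Roux and Wolff~\cite{LRW}. Their key step tells three curves through one point (a \emph{bouquet}) from three curves which close up a new loop (a \emph{necklace}). For a necklace, some finite set of auxiliary curves constrains every fourth curve. For a bouquet, whichever finite set is proposed, a surgery produces a fourth curve which escapes the constraint.

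We use a test of the same form on triples $(a,b,c)$ of horizontal divisors. The part of the bouquets is played by the triples for which some rational function has zeros $a$, poles $b$, and the value $1$ along $c$. The auxiliary curves are two fibres. We ask for a fourth divisor $d$, of the same degree as $a$, which avoids $c$, agrees with $a$ on the first fibre, and agrees with $b$ on the second. If the function exists, then $d$ is obtained by interpolating between $a$ and $b$. If it does not, then two well chosen fibres form with $c$ a necklace which obstructs every $d$.

Here is the simplest instance. In the projective line over $\Z[1/2]$, take $a=0$, $b=\infty$, $c=\{1,-1\}$, and the fibres over $7$ and $23$. A section $t\in\PP^1(\Q)$ which avoids $c$ satisfies
\[ \frac{t+1}{t-1}=\pm 2^j \qquad\text{for some } j\in\Z. \]
Modulo $7$ and modulo $23$, the number $2$ is a square and $-1$ is not. So $t\equiv 0$ modulo $7$ forces the sign $-$, while $t\equiv\infty$ modulo $23$ forces the sign $+$. In general, the generalized Jacobian of $c$ replaces the multiplicative group, and Chebotarev's theorem supplies the second fibre.

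Once these triples are recognized, we know the principal divisors of the generic fibre and the pencils that they span. Projective geometry then gives the function field, and a local argument gives the scheme.

\subsection{Idea of the proof of Theorem~\ref{thm:flexible}}

Here we follow Wiegand's back-and-forth method~\cite{W1,W2}. It requires an irreducible curve which meets a given finite union of curves in a prescribed finite set. A theorem of Rumely and Moret-Bailly provides a reducible one, and Hilbert's irreducibility theorem lets us deform it to an irreducible one. The intersections which cannot be avoided are placed on the boundary of the surface.

\subsection{Further comments}

We share with~\cite{LRW} the form of the test, but use none of its statements. Prescribing the trace of a divisor on two closed sets is also the principle of Koll\'ar's \emph{linkage}~\cite{Kollar}. Over a locally finite field, the multiplicative invariants seen by linkage are roots of unity, and they disappear when a divisor is replaced by a multiple. What rescues them here is that a fibration makes degrees visible, so that multiples can be excluded. Our use of Kummer theory and Chebotarev's theorem is in the spirit of the support problem~\cite{CS}. The passage from a projective structure on a multiplicative group to a field is due to Bogomolov and Tschinkel~\cite{BT}.

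In characteristic $p$ our results fall short of a full classification. Among smooth projective surfaces over $\Fpbar$, they leave undecided the rigidity of those with infinitely many curves of self-intersection $\leqslant 0$ and no morphism onto a curve.

\subsection{Organization of the article}

In Section~\ref{sec:config} we recognize fibres, degrees and triples from the topology. Section~\ref{sec:proof} deduces Theorems~\ref{thm:rigid} and~\ref{thm:finite}. A reader interested only in arithmetic surfaces may ignore all perfections. Section~\ref{sec:flexible}, which is independent of the other two, proves Theorem~\ref{thm:flexible} and Proposition~\ref{prop:few}.

\section{Recognizing fibres and pencils}\label{sec:config}

\subsection{Standard facts and notation}\label{ssec:notation}

A \emph{curve} on a surface is an irreducible closed subset of dimension one. A surface has countably many curves, and each has a countable infinity of closed points. Every closed point has codimension $2$ and lies on infinitely many curves. ``Almost all'' means all but finitely many. For domains and integral schemes whose field of fractions has characteristic zero, perfection is understood to change nothing.

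A \emph{fibred surface} is a normal surface $X$ with a dominant morphism of finite type $\pi\colon X\to B$ whose generic fibre is proper. Here $B$ is the spectrum of the ring of integers of a number field, or a smooth projective curve over a locally finite field $k$. A curve is \emph{horizontal} if it dominates $B$, and \emph{vertical} otherwise. We write $K$ for the function field of $B$, and $\bK$ for its perfect closure. The letters $v,w$ denote closed points of $B$, with residue fields $k_v,k_w$ and fibres $X_v,X_w$.

Since $X$ is normal, we may replace $B$ by a finite cover and suppose that $K$ is algebraically closed in the function field of $X$. In characteristic $p$ we also suppose $k$ algebraically closed in $K$. We then replace $B$ and $X$ by their normalizations in the fields obtained by adjoining $K^{1/p^e}$. For large $e$ this makes the generic fibre smooth, and it changes neither $|X|$ nor $X^\perf$.

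With these conventions, $C=X\times_B\Spec\bK$ is a smooth, projective, geometrically connected curve over an infinite perfect field. Its closed points correspond to the horizontal curves of $X$. Let $F$ be its function field. The perfect closure $\bF$ of $F$ is the function field of $X^\perf$.

The letter $U$ always denotes a nonempty affine open subset of $B$ over which $\pi$ is smooth and projective, with geometrically connected fibres. Let $R_U$ be the perfection of $\cO(U)$, and let $\cX_U=X\times_B\Spec R_U$. This scheme has the same space as $\pi^{-1}(U)$. It has the same closed fibres too, because the fields $k_v$ are perfect.

An effective divisor $a$ on $C$ extends to a relative divisor on $\cX_U$, finite and flat over $R_U$. Indeed, $a$ is defined over a finite purely inseparable extension of $K$, and we take its closure over the corresponding Dedekind ring. We denote by $\bar a\subset X$ the union of the horizontal curves given by the points of $a$. For $v\in U$, the restriction $a_v$ is a divisor on $X_v$, of degree $\deg a$ and with support $\bar a\cap X_v$. If $a$ is reduced, then its extension is \'etale over $R_U$ for $U$ small enough.

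\begin{fact}\label{fact:degree}
The degree of a closed point $a$ of $C$ is the largest integer $m$ such that $\bar a\cap X_v$ has $m$ points for infinitely many $v$.
\end{fact}

\begin{proof}
For $v\in U$ there are at most $\deg a$ points. Equality holds for almost all $v$ which split completely in the residue field of $a$. There are infinitely many such $v$ by Chebotarev's theorem. When $k$ is infinite, we apply that theorem over a finite subfield over which the extension is defined.
\end{proof}

Let $c$ be a nonzero reduced effective divisor on $C$, \'etale over $R_U$. We will use the generalized Jacobian $G$ of $\cX_U$ with modulus $c$, see~\cite[Chapter~V]{Serre} and~\cite[Chapters~8 and~9]{BLR}. It is the scheme $\mathrm{Pic}^0$ of the family of curves obtained by pinching $c$ to a section. It has the following standard properties.
\begin{itemize}
\item It is a commutative group scheme over $R_U$, an extension of the relative Jacobian $J$ by a torus $\T$. In particular, multiplication by $n\geqslant1$ is finite, flat and surjective on $G$.
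\item A relative divisor $D$ of degree zero on $\cX_U$, disjoint from $\bar c$, has a class $[D]\in G(R_U)$. The class is additive in $D$, and its value $[D]_v\in G(k_v)$ depends only on $D_v$.
\item We have $[D]=0$ if and only if, on $C$, the divisor $D$ is the divisor of a function equal to $1$ at every point of $c$.
\end{itemize}

\begin{fact}\label{fact:rank}
The group $\Gamma=G(R_U)$ has finite rank, and $\Gamma/n\Gamma$ is finite for every $n\geqslant1$.
\end{fact}

\begin{proof}
The group $J(K)$ has finite rank by the theorems of Mordell--Weil and Lang--N\'eron, since the points of an abelian variety over a locally finite field are torsion. Every point of $J(\bK)$ has a nonzero multiple in $J(K)$, because multiplication by $p$ factors through Frobenius. Next, $\T$ splits over the perfection of a finite cover of $U$. The units of that cover form a group of finite rank, and perfection does not change this rank. So $\Gamma$ has finite rank $r$.

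The $n$-torsion $\Gamma[n]$ is finite. Every finitely generated subgroup $\Delta\subset\Gamma$ satisfies $\#(\Delta/n\Delta)\leqslant n^r\,\#\Gamma[n]$, so the same bound holds for $\Gamma/n\Gamma$.
\end{proof}

Over number fields we will also need the following theorem of Pink.

\begin{fact}[\cite{Pink}]\label{fact:Pink}
Let $x$ be a point of infinite order on an abelian variety over a number field, and let $\ell$ be a prime. At infinitely many places of good reduction, the order of the reduction of $x$ is divisible by $\ell$.
\end{fact}

\subsection{Fibres and degrees}

Our theorems do not assume that $Y$ is fibred, so we begin by proving it. The last paragraph of the proof is a simple case of the known results on families of disjoint divisors, see~\cite{BPS}.

\begin{lemma}\label{lem:fibres}
Let $X\to B$ be a fibred surface, $Y$ a normal surface, and $\Phi\colon|X|\to|Y|$ a homeomorphism. Then $Y$ has a structure of fibred surface $Y\to B'$ such that $\Phi$ and $\Phi^{-1}$ preserve horizontal curves. Moreover, there is a bijection $v\mapsto v'$ between cofinite sets of closed points of $B$ and $B'$ such that $\Phi(X_v)=Y_{v'}$.
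\end{lemma}

\begin{proof}
Fix $U$, and put $f_v=\Phi(X_v)$ for $v\in U$. These curves are pairwise disjoint. As $\pi$ is proper over $U$, they have the following property:
\begin{equation}\tag{$*$}
\text{a curve which meets $f_w$ and differs from it meets every $f_v$.}
\end{equation}
Let $\overline Y$ be a normal projective closure of $Y$, over $\Z$ or over the ground field, and let $L$ be an ample line bundle on it.

We claim that each $f_v$ is projective over a field. Suppose that $f_v$ is not. Choose $w\neq v$ and a closed point $y\in f_w$. Let $E_1,E_2$ be the reduced closures of $f_v,f_w$ in $\overline Y$, and put
\[ T_1=E_1\smallsetminus Y,\qquad T_2=(E_2\smallsetminus Y)\cup\{y\}. \]
Each $T_i$ is finite, so it is the support of an effective Cartier divisor on $E_i$. There are two possibilities for $E_i$. It may be the spectrum of an order in a number field, and then its Picard group is finite. Or it may be a projective curve over a locally finite field; then line bundles of degree zero are torsion, and $T_i$ is nonempty. In both cases, some positive power of $L$ has a section $s_i$ over $E_i$ with zero set $T_i$.

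We have $E_1\cap E_2\subset T_1\cap T_2$. So suitable powers of $s_1$ and $s_2$ are sections of the same power of $L$, and vanish on the scheme $E_1\cap E_2$. They glue to a section over $E_1\cup E_2$. By Serre vanishing, a power of this section extends to $\overline Y$. A component through $y$ of its zero set gives a curve of $Y$ which meets $f_w$, differs from it, and misses $f_v$. This contradicts~$(*)$ and proves the claim. In particular, the $f_v$ are closed in $\overline Y$.

If $Y$ is arithmetic, the $f_v$ are therefore contracted by $\overline Y\to\Spec\Z$. Otherwise, the divisor class group of $\overline Y$ has finite rank, because on a resolution the N\'eron--Severi group is finitely generated and $\mathrm{Pic}^0$ is torsion. So some nonzero combination of the $f_v$ is the divisor of a rational function. Its zeros and poles are disjoint, hence it defines a morphism $\overline Y\to\PP^1$, and this morphism contracts every $f_v$. In both cases, let $\overline Y\to B'$ be the Stein factorization. Almost all its fibres are irreducible, so almost all $f_v$ are whole fibres. These lie in $Y$, hence $\overline Y\smallsetminus Y$ does not dominate $B'$, and $Y\to B'$ has a proper generic fibre. A curve of $Y$ is horizontal if and only if it meets infinitely many $f_v$, and the same criterion holds in $X$ with the $X_v$. Finally, on each side almost all vertical curves are whole fibres, which gives the bijection.
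\end{proof}

From now until the end of Section~\ref{sec:proof}, we fix $X$, $Y$ and $\Phi$ as in this lemma. We apply the conventions of Section~\ref{ssec:notation} to both surfaces, and use primes for the objects attached to $Y$. The situation is now symmetric in $X$ and $Y$. The map $\Phi$ gives a bijection between the closed points of $C$ and of $C'$, which we extend linearly to an isomorphism $\varphi$ between their groups of divisors. By Fact~\ref{fact:degree}, \emph{$\varphi$ preserves degrees}.

\subsection{A property characterizing pencils}

A \emph{triple} $(a,b,c)$ consists of three nonzero reduced effective divisors on $C$, with pairwise disjoint supports, such that $\deg a=\deg b$. It is \emph{of pencil type} if $a-b=\dv(u)$ for some $u\in F^*$ equal to $1$ at every point of $c$.

We denote by $P(a,b,c)$ the following property.

\smallskip
\emph{For every sufficiently small $U$, and all distinct $v,w\in U$, there is an effective divisor $d$ on $C$ such that $\deg d=\deg a$ and}
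\[ \bar d\cap\bar c\cap\pi^{-1}(U)=\emptyset,\qquad
   \bar d\cap X_v=\bar a\cap X_v,\qquad
   \bar d\cap X_w=\bar b\cap X_w. \]
All three conditions are equalities of sets.

\begin{proposition}\label{prop:types}
A triple $(a,b,c)$ is of pencil type if and only if $P(a,b,c)$ holds.
\end{proposition}

Property $P$ mentions only fibres, degrees and intersections of closed sets, and we have seen that $\Phi$ preserves them. So the proposition has the following consequence.

\begin{corollary}\label{cor:types}
A triple $(a,b,c)$ is of pencil type if and only if $(\varphi a,\varphi b,\varphi c)$ is.
\end{corollary}

\subsection{Proof of Proposition~\ref{prop:types}}

The direct implication is the surgery.

\begin{lemma}\label{lem:surgery}
If $(a,b,c)$ is of pencil type, then $P(a,b,c)$ holds.
\end{lemma}

\begin{proof}
Let $u$ be as in the definition. For $U$ small enough, $u$ extends to a finite flat morphism $\cX_U\to\PP^1_{R_U}$ of degree $\deg a$. Over $U$, the preimages of $0=[0:1]$ and $\infty=[1:0]$ are $\bar a$ and $\bar b$, and $\bar c$ maps to $[1:1]$. Given $v\neq w$, choose $\rho\in\cO(U)$ with $\rho(v)=0$ and $\rho(w)=1$. The section $[\rho:\rho-1]$ of $\PP^1_{R_U}$ equals $0$ at $v$, equals $\infty$ at $w$, and nowhere equals $[1:1]$. Its preimage under $u$ gives the required $d$.
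\end{proof}

For the converse we must find the two fibres which obstruct. This is the purpose of the next lemma, in which $G$ and $\Gamma=G(R_U)$ are as in Section~\ref{ssec:notation}.

\begin{lemma}\label{lem:twofibres}
Let $\delta\in\Gamma$ be nonzero. Then there are distinct $v,w\in U$ such that no $\gamma\in\Gamma$ satisfies both $\gamma_v=0$ and $\gamma_w=\delta_w$.
\end{lemma}

\begin{proof}
Let $\overline K$ be an algebraic closure of $K$. We say that $v$ is \emph{good for $n$} if $G(\overline{k_v})$ and $G(\overline K)$ have the same number of $n$-torsion points. This holds whenever $n$ is prime to the characteristic of $k_v$. If $K$ has characteristic $p$, then almost all $v$ are good for all $n$ at once, since the $p$-rank of $J_v$ takes its generic value for almost all $v$.

Suppose that $v$ is good for $n$, and fix a place of $\overline K$ above $v$. For $\gamma\in\Gamma$, let $Z_\gamma\subset G$ be the preimage of $\gamma$ under multiplication by $n$. It is finite and flat over $R_U$, so the reduction map
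\[ Z_\gamma(\overline K)\longrightarrow Z_\gamma(\overline{k_v}) \]
is onto. The two sets are torsors under the respective $n$-torsion groups, so the map is a bijection. It is equivariant for the decomposition group. We deduce two things.
\begin{enumerate}
\item Reduction at $v$ is injective on $\Gamma[n]$.
\item Inertia at $v$ acts trivially on $Z_\gamma(\overline K)$. If $k_v$ is finite, then $\gamma_v\in nG(k_v)$ if and only if the Frobenius at $v$ fixes a point of $Z_\gamma(\overline K)$.
\end{enumerate}

\emph{Choice of $v$ when the residue fields are finite.}
We look for $n$ and for $v$ good for $n$ such that $\delta_v\notin nG(k_v)$. Note that $\delta_v\neq0$ for almost all $v$. In characteristic $p$, take such a $v$ which is good for all integers, and take $n=\#G(k_v)$.

In characteristic zero, it is enough to find $v$ such that the order of $\delta_v$ has a prime factor other than the characteristic $p_v$ of $k_v$. Indeed, we may then take for $n$ the prime-to-$p_v$ part of $\#G(k_v)$. Consider the image of $\delta$ in $J(K)$. If it has infinite order, we apply Fact~\ref{fact:Pink} with $\ell=2$, and choose $p_v$ odd. If it has finite order $m>1$, then its reduction still has order $m$ whenever $p_v\nmid m$. If it is zero, then $\delta_v$ lies in $\T(k_v)$, whose order is prime to $p_v$, and any $v$ with $\delta_v\neq 0$ will do.

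\emph{Choice of $w$ when the residue fields are finite.}
Up to isomorphism, the Galois set $Z_\gamma(\overline K)$ depends only on the class of $\gamma$ in $\Gamma/n\Gamma$. This group is finite by Fact~\ref{fact:rank}. Hence the absolute Galois group of $\bK$, which is that of $K$, acts on all these sets through one finite quotient, unramified at $v$. By Chebotarev's theorem there is $w\neq v$ in $U$, good for $n$, with the same Frobenius class as $v$ in this quotient. By~(2),
\[ \gamma_v\in nG(k_v)\iff\gamma_w\in nG(k_w)\qquad\text{for all }\gamma\in\Gamma. \]
Suppose that $\gamma_v=0$ and $\gamma_w=\delta_w$. Then $\delta-\gamma$ vanishes at $w$, so $\delta_v=(\delta-\gamma)_v$ lies in $nG(k_v)$. This contradicts the choice of $v$.

\emph{The case of an infinite constant field $k$.}
Choose $v$ good for all integers, with $\delta_v\neq0$. By Fact~\ref{fact:rank}, there is a finite subfield $k_0\subset k$ over which $U$, $G$, $\delta$, the closed subscheme $v$, and a maximal independent family of $\Gamma$ are all defined. The group $\Gal(k/k_0)$ acts on $\Gamma$. Its fixed subgroup $\Gamma_0$ is the group of sections of the model over $k_0$, and $\Gamma/\Gamma_0$ is torsion.

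Suppose that $\gamma_v=0$, and let $\sigma\in\Gal(k/k_0)$. Then $\sigma\gamma-\gamma$ is torsion, and it vanishes at $v$ because $\sigma$ preserves $v$. By~(1) it is zero. So every $\gamma$ which vanishes at $v$ lies in $\Gamma_0$. We now apply the finite case to the model over $k_0$, with the point below $v$ as first point. This gives a second point, and any $w$ above it satisfies the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:types}]
In view of Lemma~\ref{lem:surgery}, we suppose that $(a,b,c)$ is not of pencil type. Let $U$ be any open set so small that $a$, $b$ and $c$ are \'etale and pairwise disjoint over $R_U$. Then $\delta=[b-a]$ is a nonzero element of $\Gamma$. Let $v,w$ be given by Lemma~\ref{lem:twofibres}, and suppose that a divisor $d$ as in $P(a,b,c)$ exists for $U,v,w$.

The divisors $d_v$ and $a_v$ have the same support and the same degree, and $a_v$ is reduced. Hence $d_v=a_v$, and likewise $d_w=b_w$. Since $\bar d$ avoids $\bar c$ over $U$, the class $\gamma=[d-a]$ is defined in $\Gamma$. It satisfies $\gamma_v=0$ and $\gamma_w=\delta_w$, which is impossible. So $P(a,b,c)$ fails.
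\end{proof}

\section{Proof of Theorems~\ref{thm:rigid} and~\ref{thm:finite}}\label{sec:proof}

\subsection{From function fields to schemes}

Each curve $e$ of $X$ defines a valuation ring $\cO_e\subset\bF$ of rank one, the local ring of $X^\perf$ at the generic point of $e$. By normality, the local ring of $X^\perf$ at a closed point $x$ is the intersection of the rings $\cO_e$ over the curves $e$ through $x$. The following proposition shows that it is enough to control the horizontal curves.

\begin{proposition}\label{prop:extend}
Let $\theta\colon\bF\to\bF'$ be a field isomorphism such that $\theta(\cO_e)=\cO_{\Phi(e)}$ for every horizontal curve $e$. Then $\Phi$ is induced by an isomorphism $X^\perf\to Y^\perf$.
\end{proposition}

\begin{proof}
We identify the two fields by $\theta$. Let $x$ be a closed point, and let $A,A'$ be the local rings of the perfections at $x$ and $\Phi(x)$. Choose a horizontal curve $e$ through $x$. We claim that every $h\in A$ which vanishes along $e$ belongs to $A'$.

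For a prime $\ell$, put $Q_\ell(T)=1+T+\dots+T^{\ell-1}$. The element $Q_\ell(h)$ is a unit of $A$, so it vanishes along no horizontal curve through $\Phi(x)$. The polynomials $Q_\ell$ are monic, and any two of them generate the unit ideal of $\Z[T]$. Hence along any given curve at most one of the $Q_\ell(h)$ vanishes. Only finitely many vertical curves pass through $\Phi(x)$. So for some $\ell$, the function $Q_\ell(h)$ vanishes along no curve through $\Phi(x)$, which means that $g=1/Q_\ell(h)$ lies in $A'$. Now $g-1$ vanishes along $\Phi(e)$, hence at $\Phi(x)$, and so $g$ is a unit of $A'$. Thus $Q_\ell(h)\in A'$. It follows that $h$ is integral over $A'$, which proves the claim.

Fix a nonzero $h$ as in the claim, and let $f\in A$. Then $hf^j\in A'$ for all $j\geqslant0$. So $f$ has no pole along a curve through $\Phi(x)$, and $f\in A'$. By symmetry, $A=A'$. The ring of functions on a nonempty open set is the intersection of the local rings at its closed points. Therefore $\Phi$ and $\theta$ identify the two structure sheaves.
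\end{proof}

\subsection{Principal divisors}

For a nonzero reduced effective divisor $c$ on $C$, let $\cU_c\subset F^*$ be the group of functions equal to $1$ at every point of $c$. We call a nonconstant function \emph{simple} if all its zeros and poles are simple. Corollary~\ref{cor:types} concerns only simple functions, and the next lemma removes this restriction.

\begin{lemma}\label{lem:simple}
The group $\cU_c$ is generated by its simple elements.
\end{lemma}

\begin{proof}
Let $x$ be a closed point of $C$ outside $c$, and let $\Sigma$ be a finite set of closed points containing $x$ and $c$. We first find $f\in\cU_c$ with $\dv(f)=x+z-z'$, where $z,z'$ are nonzero reduced effective divisors, disjoint from each other and from $\Sigma$.

Take $z'$ reduced and disjoint from $\Sigma$, of degree so large that $z'-x-c$ is very ample and nonspecial. Let $V\subset H^0(C,\cO(z'-x))$ be the space of functions whose restriction to $c$ is a constant of $\bK$. As $z'-x-c$ is nonspecial, $V$ contains a function equal to $1$ on $c$. It also contains $H^0(C,\cO(z'-x-c))$. So the linear system given by $V$ has no base point, and embeds $C\smallsetminus c$. Since $\bK$ is infinite, Bertini's theorem gives a member $z$ which is reduced and avoids $\Sigma$ and $z'$. After scaling, the corresponding function is the desired $f$.

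Now let $u\neq1$ be in $\cU_c$. Write $\dv(u)=\sum_i\varepsilon_ix_i$ with $\varepsilon_i=\pm1$, repetitions being allowed. Choose successively functions $f_i$ as above for the points $x_i$, in such a way that all the divisors $z_i,z_i'$ are pairwise disjoint. Then the $f_i$ are simple, and so is $u\prod_if_i^{-\varepsilon_i}$.
\end{proof}

Combining the lemma with Corollary~\ref{cor:types}, we get
\begin{equation}\label{eq:modulus}
\varphi\bigl(\dv(\cU_c)\bigr)=\dv(\cU_{\varphi c}).
\end{equation}
Every nonconstant $u$ belongs to $\cU_c$ when $c$ is a zero of $u-1$. So $\varphi$ and $\varphi^{-1}$ preserve principal divisors. As $C$ and $C'$ are projective, we obtain a group isomorphism
\[ \psi\colon F^*/\bK^*\longrightarrow F'^*/\bK'^*,\qquad \dv(\psi u)=\varphi(\dv u). \]

\subsection{Lines}

The group $F^*/\bK^*$ is also the projective space of the $\bK$-vector space $F$. We write $\langle f,g\rangle$ for the line through two distinct points.

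\begin{lemma}\label{lem:lines}
The maps $\psi$ and $\psi^{-1}$ send lines into lines.
\end{lemma}

\begin{proof}
We have $\langle f,g\rangle=f\langle1,g/f\rangle$, and $\psi$ is multiplicative. By symmetry, it therefore suffices to prove that
\begin{equation}\label{eq:line}
\psi(\langle1,u\rangle)\subset\langle1,\psi u\rangle
\end{equation}
for every nonconstant $u$. Let $u'\in F'$ represent $\psi u$.

Suppose first that $u$ is separating, that is, $F/\bK(u)$ is separable. For almost all $\lambda\in\bK^*$, the divisor of zeros $c$ of $u-\lambda$ is reduced. Then $u/\lambda\in\cU_c$, and by~\eqref{eq:modulus} the function $u'$ takes a constant value $\lambda'\in\bK'^*$ on $\varphi c$. The polar divisor of $u'-\lambda'$ is the image under $\varphi$ of that of $u$, so its degree is $\deg c=\deg\varphi c$. Hence the divisor of zeros of $u'-\lambda'$ is exactly $\varphi c$. In other words, $\psi(u-\lambda)$ is the class of $u'-\lambda'$.

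Now let $\lambda\in\bK$ be arbitrary. We apply the above to $u$ and to $u-\lambda$. For almost all $\mu\in\bK$, the point $\psi(u-\mu)$, which differs from $1$, lies on both $\langle1,\psi u\rangle$ and $\langle1,\psi(u-\lambda)\rangle$. So these two lines coincide. This proves~\eqref{eq:line} for separating $u$, and the same statement holds for $\psi^{-1}$.

It remains to treat the other functions, when $\bK$ has characteristic $p>0$. We first check that $\bK'$ has characteristic $p$ too. Otherwise, choose a separating $t'\in F'$, representing $\psi t$ for some $t$. Then $t'^p$ is separating, so for $\mu\in\bK'$ the point $\psi^{-1}(t'^p-\mu)$ lies on $\langle1,t^p\rangle$. Every function on this line is a $p$-th power, as $\bK$ is perfect. But $t'^p-\mu$ has simple zeros for almost all $\mu$, a contradiction.

Finally, any nonconstant $u$ equals $u_0^q$, with $u_0$ separating and $q$ a power of $p$. In both fields, taking $q$-th powers sends lines onto lines. So~\eqref{eq:line} for $u$ follows from~\eqref{eq:line} for $u_0$.
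\end{proof}

\subsection{End of the proof}

We use the fundamental theorem of projective geometry~\cite{Baer}: a bijection between projective spaces of dimension at least two, possibly infinite, which preserves collinearity in both directions, is induced by a semilinear bijection, unique up to a scalar.

\begin{proof}[Proof of Theorems~\ref{thm:rigid} and~\ref{thm:finite}]
In both theorems $X$ is a fibred surface, so all the above applies. By Lemma~\ref{lem:lines}, $\psi$ is induced by a semilinear bijection $\theta\colon F\to F'$, which we normalize by $\theta(1)=1$. We argue as in~\cite{BT}. For $f\in F^*$, the semilinear bijections $g\mapsto\theta(fg)$ and $g\mapsto\theta(f)\theta(g)$ induce the same projective map and agree at $1$. So they are equal, and $\theta$ is a field isomorphism. It satisfies $\dv(\theta u)=\varphi(\dv u)$. Its extension to the perfect closures therefore satisfies the hypothesis of Proposition~\ref{prop:extend}, and this gives the required isomorphism.

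For uniqueness, consider an automorphism of $X^\perf$ which is the identity on $|X|$, and let $\alpha$ be its action on $\bF$. It preserves $\cO_e$ for every horizontal curve $e$, hence it preserves the intersection $\bK$ of these rings. In characteristic $p$, the field $\alpha(F)$ is finitely generated over $\bK$, with perfect closure $\bF$. In transcendence degree one over a perfect field, the only such fields are the $F^{p^j}$, $j\in\Z$. After composing with a power of Frobenius, we may thus suppose $\alpha(F)=F$, which is automatic in characteristic zero. Then $\alpha$ preserves the divisor of each $u\in F^*$, so $\alpha(u)=\lambda_uu$ with $\lambda_u\in\bK^*$. For nonconstant $u$, the relation $1+\lambda_uu=\lambda_{1+u}(1+u)$ forces $\lambda_u=1$. The nonconstant functions generate $F$, so $\alpha$ is the identity.
\end{proof}

\section{Surfaces with many homeomorphisms}\label{sec:flexible}

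\subsection{Curves with prescribed intersections}

We will use Rumely's existence theorem~\cite{Rumely}, in the geometric form given by Moret-Bailly.

\begin{fact}[\cite{MB}]\label{fact:MB}
Let $B$ be the spectrum of the ring of integers of a number field. Let $Z\to B$ be separated, surjective and of finite type, with $Z$ irreducible and with geometrically irreducible generic fibre. Then $Z$ has an irreducible closed subscheme which is finite and surjective over $B$.
\end{fact}

\begin{lemma}\label{lem:prescribe}
Let $X$ be an arithmetic surface whose generic fibre is not proper. Let $W\subset X$ be a finite union of curves, and $T\subset W$ a finite set of closed points. Then there is a curve $e$ of $X$ with $e\cap W=T$.
\end{lemma}

\begin{proof}
Let $\mu\colon S\to\overline X$ be a projective resolution of singularities~\cite{Lipman} of a projective closure of $X$ over $\Z$. Let $S\to B$ be the Stein factorization of $S\to\Spec\Z$. By hypothesis, some horizontal curve $H\subset S$ is disjoint from $\mu^{-1}(X)$.

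Choose a finite set $T_0\subset S$ of closed points with $\mu(T_0)=T$. Choose a nonempty finite union $W_h$ of horizontal curves other than $H$, containing all the horizontal curves in the closure of $\mu^{-1}(W)$. Add to $W_h$ a finite nonempty set of whole fibres, to obtain a set $W_1$ containing $\mu^{-1}(W)$, all the reducible fibres, and all the fibres which meet $T_0\cup(H\cap W_h)$. Put
\[ T_1=T_0\cup(H\cap W_1). \]
As $H$ meets every fibre, a fibre is contained in $W_1$ if and only if it meets $T_1$.

It suffices to find infinitely many horizontal curves $e_1\subset S$ with $e_1\cap W_1=T_1$. Indeed, almost all of them meet $\mu^{-1}(X)$, and then $e=\mu(e_1)\cap X$ is a curve with $e\cap W=T$.

Let $y\in T_1$. Blow up all the points of $T_1$. Then remove the strict transform of $W_1$, and the exceptional curves above the other points of $T_1$ in the fibre of $y$. The remaining open set surjects onto $B$: each fibre contained in $W_1$ keeps part of an exceptional curve, and the other fibres lose finitely many points. Fact~\ref{fact:MB} gives a curve in this open set which is finite and surjective over $B$. Its image in $S$ is a horizontal curve $e_y$ such that $y\in e_y\cap W_1\subset T_1$.

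Let $D=\sum_ye_y$, and let $f$ be the canonical section of $\cO_S(mD)$. The zero set of $f$ meets $W_1$ exactly in $T_1$. For $m$ large, Riemann--Roch gives a section $g$ of $\cO_S(mD)$ over the generic fibre which vanishes at the points of $W_h$ and at no point of $D$. After multiplication by a nonzero integer, $g$ extends to $S$ and vanishes on all of $W_1$.

For $t\in\Z$, the zero set of $f+tg$ has pure dimension one, and meets $W_1$ exactly in $T_1$. It contains no vertical curve. Indeed, a vertical curve is either contained in $W_1$, or is a whole fibre which meets $W_h$ outside $T_1$. Its components therefore correspond to the points above $-t$ of the nonconstant morphism $f/g\colon S_\Q\to\PP^1_\Q$. By Hilbert's irreducibility theorem, there is a single such point for infinitely many $t\in\Z$. These values of $t$ give infinitely many distinct curves $e_1$.
\end{proof}

\subsection{Back and forth}

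The following construction is Wiegand's~\cite{W1,W2}.

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
Lemma~\ref{lem:prescribe} applies both to $X$ and to $X'=\Spec\Z[x]$. Let $\phi\colon W\to W'$ be a homeomorphism between finite unions of curves of $X$ and $X'$, and let $e\not\subset W$ be a curve of $X$. The set $T=e\cap W$ is finite, so there is a curve $e'$ of $X'$ with $e'\cap W'=\phi(T)$. We send the generic point of $e$ to that of $e'$, and choose any bijection between the closed points of $e\smallsetminus T$ and those of $e'\smallsetminus\phi(T)$. This extends $\phi$ to a homeomorphism $W\cup e\to W'\cup e'$. In the same way we may add any given curve to $W'$.

We start from the empty map and alternate these two steps, along enumerations of the curves of $X$ and $X'$. Every closed point lies on a curve. So, after matching the two generic points, we obtain a bijection $|X|\to|X'|$ which preserves closed points and curves in both directions. It is a homeomorphism.
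\end{proof}

For Proposition~\ref{prop:few}, two published results over $\Fpbar$ replace Lemma~\ref{lem:prescribe}. By~\cite{WK}, if $W$ is a finite union of curves on an irreducible projective surface, and $T\subset W$ is a finite set of closed points meeting every component of $W$, then some curve meets $W$ exactly in $T$. By~\cite{Artin}, a union of curves with negative definite intersection matrix on a smooth projective surface can be contracted to finitely many points of a projective surface.

\begin{proof}[Proof of Proposition~\ref{prop:few}]
Let $W_0$ be the union of the curves of self-intersection $\leqslant0$, and let $H$ be a smooth ample curve. We consider homeomorphisms $\phi\colon W\to W'$ between finite unions of curves containing $W_0\cup H$, which send each component of $W_0\cup H$ to itself.

Let $e\not\subset W$ be a curve, and $T=e\cap W$. Let $Z$ be the union of the components of $W$ which miss $T$. As $e^2>0$, the Hodge index theorem shows that $Z$ has a negative definite intersection matrix. So $Z\subset W_0$, and $Z=\phi(Z)$ is also the union of the components of $W'$ which miss $\phi(T)$. Contract $Z$. Since $H$ meets every component of $Z$, the image of $W'$ is a union of curves, and each of them meets the image of $\phi(T)$. By~\cite{WK}, some curve meets the image of $W'$ exactly in the image of $\phi(T)$. It avoids the image of $Z$, so it lifts to a curve $e'$ of $X$ with $e'\cap W'=\phi(T)$.

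The back-and-forth construction therefore applies, and every permutation of the closed points of $H\smallsetminus W_0$ extends to a homeomorphism of $|X|$. Now consider the partition of the closed points of $H$ into the fibres of a separating function of degree at least two. The above permutations carry it to uncountably many different partitions. An automorphism of $X^\perf$ which preserves $H$ carries it to the partition defined by another rational function on $H$, and there are only countably many of these. So some of our homeomorphisms are not induced by automorphisms.
\end{proof}

\end{document}
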